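# Massively Parallel Constant-round Exact Edit Distance

Claude

*Autonomous unpublished manuscript*

## Abstract

Since the work of Apostolico, Atallah, Larmore and McFaddin [AALM90], parallel algorithms for edit distance have merged blocks of the dynamic programming table a few at a time. In the Massively Parallel Computation (MPC) model with strongly sublinear memory, this gives $O(\log n)$ rounds, and the known constant-round algorithms are approximate. We give a deterministic algorithm for *exact* edit distance and longest common subsequence that takes $O(1)$ rounds with $O(n^\epsilon)$ memory per machine, for every constant $0<\epsilon<1$. Its total memory is strongly subquadratic and its total work is $O(n^2)$. The main step merges polynomially many blocks at once, even though no single block fits on a machine. The same method computes exact longest increasing subsequence, weighted edit distance and dynamic time warping in $O(1)$ rounds.

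## 1 Introduction

This paper concerns the number of parallel rounds needed to compare two strings of length $n$ exactly. Their *edit distance* is the least number of insertions, deletions and substitutions that turn one into the other. The textbook dynamic program takes $O(n^2)$ time, and the Strong Exponential Time Hypothesis rules out a polynomial improvement [BI15]. The classic PRAM algorithms [AP88, AALM90] cut its table into blocks and summarize each block by a matrix of boundary-to-boundary distances. These matrices are *Monge*, and neighboring blocks are merged by a min-plus product. The same scheme applies to longest common subsequence (LCS), longest increasing subsequence (LIS) and dynamic time warping. For unit costs, Tiskin [Tis08, Tis15] showed that a summary can be stored as a single permutation.

These problems have been a test case for dynamic programming in the *Massively Parallel Computation* (MPC) model [KSV10], where most results are approximate. Im, Moseley and Sun [IMS17] gave a constant-round $(1+\eta)$-approximation for LIS. Boroujeni et al. [BEG+18] gave a $(3+\eta)$-approximation for edit distance in $O(\log n)$ rounds. Hajiaghayi, Seddighin and Sun [HSS19] obtained constant-round $(1+\eta)$-approximations for edit distance and LCS. Chang and Zheng [CZ24] did the same for weighted edit distance with $O(n^\epsilon)$ memory per machine, for any constant $\epsilon>0$.

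The best exact result that we know of in this memory regime is due to Koo [Koo24]. He multiplies *two* permutation summaries in $O(1)$ rounds. This gives $O(\log n)$ rounds for LIS with near-linear total memory, and for LCS and hence edit distance with $\widetilde O(n^2)$ total memory. The logarithm is the depth of the merge tree, so faster multiplication of two summaries cannot remove it. The question left open is whether exactness requires a growing number of rounds.

Hajiaghayi, Knittel, Saleh and Su [HKSS22] removed a similar logarithm from tree contraction. They contract $n^{\Omega(1)}$ vertices at a time, so a constant number of phases suffices. Their groups are intervals of a preorder traversal, which interact with the rest of the tree in a simple way. The few *big* vertices that obstruct contraction are treated apart from the *small* ones.

We bring these ideas to string comparison, where there are two new difficulties. First, the algorithm of [HKSS22] contracts each group inside one machine, whereas our summaries have size up to $n$. Second, it runs in the stronger *adaptive* MPC model, where a machine can follow a long sequence of pointers within a round. We work in standard MPC, where the 1-vs-2-Cycle conjecture says that this is impossible for general pointers.

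### 1.1 The MPC Model

**Definition 1.** In the **MPC model**, the input is spread over machines that each have $O(n^\epsilon)$ words of $O(\log n)$ bits, for a constant $0<\epsilon<1$. In a round, each machine computes locally and then sends and receives $O(n^\epsilon)$ words. The **total memory** is the sum of the memories of the machines, and the **work** is the sum of their running times.

We use one external result. *Sorting and prefix sums, under any associative operation, of $n^{O(1)}$ records take $O(1/\epsilon)$ deterministic rounds, with linear total memory and near-linear work* [Goo99, GSZ11]. A constant number of these calls also performs a batch of table lookups or predecessor searches, copies records, or gathers each small group of equal-key records on one machine. We call all of these operations *primitives*.

### 1.2 Our Contributions

Throughout, $0<\gamma<\epsilon<1$ are arbitrary constants. All algorithms are deterministic and use $O(n^\epsilon)$ memory per machine. We write $\otimes$ for the min-plus product.

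Our first result pushes a vector through polynomially many Monge matrices at once.

**Theorem 1.** *There is $\delta=\Omega(\gamma^2)$ for which the following holds. Let $d_0$ be a vector of length $N\le n^{O(1)}$ and let $A_1,\dots,A_k$ be $N\times N$ Monge matrices, where $k\le n^\delta$ and all entries are integers of magnitude $n^{O(1)}$. Then all vectors $d_i=d_{i-1}\otimes A_i$ can be computed in $(1/\gamma)^{O(1)}$ MPC rounds with $O(Nn^\gamma)$ total memory. The matrices are read through $(1/\gamma)^{O(1)}$ batches of $O(Nn^\gamma)$ entry queries.*

The proof has three parts.

1. We show that *monotone* pointers can be followed in constant rounds (§3.1). A coarse copy of the instance predicts where every optimal walk goes, except at a few big elements, which form a smaller instance.
2. We solve reachability in layered digraphs drawn on a line, in which each vertex points to intervals around itself (§3.2). Each phase contracts polynomially many consecutive blocks, with part 1 as the contracting function.
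3. We improve estimates of the vectors $d_i$ by a polynomial factor per phase (§3.3). The current estimates define a forest. In the preorder of this forest, the improvement step is an instance of part 2.

**Remark 1.** Theorem 1 does not conflict with the 1-vs-2-Cycle conjecture. Products of arbitrary matrices can compose arbitrary permutations, but the optimal predecessors in a Monge product are monotone.

Applying Theorem 1 to every row of a product would take quadratic memory. Our second result avoids this for unit costs. In that case a block of the table is a network of comparators, and its summary is a permutation that we call its *signature* (§2.3).

**Theorem 2.** *Given the signatures of $k\le n^\delta$ networks on $N\le n^{O(1)}$ wires, the signature of their concatenation can be computed in $(1/\gamma)^{O(1)}$ MPC rounds with $O(Nn^\gamma)$ total memory.*

With these tools, a merge tree of constant depth suffices.

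**Theorem 3.** *For sequences of length at most $n$, the following can be computed exactly in $(1/\gamma)^{O(1)}$ MPC rounds:*

1. *edit distance and the length of an LCS, with $O(n^{2-\epsilon+\gamma})$ total memory and $O(n^2)$ work;*
2. *the length of an LIS, with $O(n^{1+\gamma})$ total memory;*
3. *weighted edit distance and dynamic time warping, for nonnegative integer costs bounded by $n^{O(1)}$, with $O(n^{2+\gamma})$ total memory.*

Part 1 improves on [Koo24] in both rounds and total memory. Part 2 reduces the rounds from $O(\log n)$ to $O(1)$, but uses a factor $n^\gamma$ more total memory. We have not optimized the exponents, and they are large.

### 1.3 Paper Outline

Section 2 fixes our cost conventions and introduces Monge matrices, monotone systems and comparator networks. Section 3 proves Theorem 1 (§3.1–§3.3) and Theorem 2 (§3.4). Section 4 derives the three parts of Theorem 3.

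## 2 Preliminaries

Let $\ell=\lceil C/\gamma^2\rceil$ for a sufficiently large constant $C$, and let $\delta=1/\ell$. From now on, $k$ is the least power of $4$ that is at least $n^\delta$. All arguments apply unchanged when fewer than $k$ matrices or networks are given. We assume that $n$ is large, so $k$ exceeds any fixed multiple of $\log n$.

**Definition 2.** A task of size $N\le n^{O(1)}$ is **cheap** if it can be solved in $\ell^{O(1)}$ steps with total memory and work $Nk^{O(\log\ell)}$. A step is a primitive, a collection of independent computations on $k^{O(1)}$ words each, or a batch of entry queries to the input matrices, if there are any.

By the choice of $\ell$, we have $k^{O(\log \ell)}\le n^{\gamma/2}$. A cheap task therefore takes $(1/\gamma)^{O(1)}$ rounds and $O(Nn^\gamma)$ memory and work.

By tagging records, many instances can be solved together as one cheap task whose size is the sum of their sizes. Cheapness is also preserved under $\ell^{O(1)}$ sequential repetitions and under a constant depth of subroutine calls. We often use *$k$-ary search*, which locates a threshold in a monotone sequence of length $n^{O(1)}$ with $O(\ell)$ batches of $k$ probes.

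### 2.1 Monge Matrices

The min-plus product is $(A\otimes A')(a,c)=\min_b\,(A(a,b)+A'(b,c))$. Vectors are matrices with one row.

**Definition 3.** A matrix $A$ is **Monge** if $A(a,b)+A(a',b')\le A(a,b')+A(a',b)$ whenever $a\le a'$ and $b\le b'$.

The property is preserved under sums, transposition, monotone reindexing of rows and columns, and addition of a constant to a row or column.

It is also preserved under $\otimes$. For $a\le a'$ and $c\le c'$, let $b$ and $b'$ attain the entries $(a,c')$ and $(a',c)$ of the product. Then apply the inequality to the second factor if $b\le b'$, and to the first factor otherwise.

Finally, the first row that attains the minimum of column $b$ is a nondecreasing function of $b$. This leads to the usual divide-and-conquer search (see [AP88]).

**Lemma 1.** *For an $N\times N'$ Monge matrix:*

*(a) finding the minimum of every column, and the first row attaining it, is a cheap task of size $N+N'$;*

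*(b) answering $q$ queries, each for the minimum of a column over an interval of rows, is a cheap task of size $N+q$.*

*Proof.* (a) Suppose that the answers are known for the columns whose index is divisible by $k^s$. For each column divisible by $k^{s-1}$, scan the rows between the answers of the two enclosing known columns. Use the first or last row where there is no such column. This makes $O(k(N+N'))$ queries, and $O(\ell)$ values of $s$ suffice.

(b) Split each query into $O(\log N)$ dyadic intervals. For each dyadic interval, apply (a) to its rows and to the columns queried with it. The sizes sum to $O((N+q)\log N)$. ∎

### 2.2 Monotone Systems

**Definition 4.** A **monotone system** consists of nonempty finite totally ordered sets $C_1,\dots,C_r$, called **chains**, and nondecreasing maps $f_{ij}:C_i\to C_j$ for all $i<j$. Its **size** is $\max_i|C_i|$.

A **walk** is a sequence $u_0\in C_{i_0},\dots,u_m\in C_{i_m}$ with $i_0<\dots<i_m$ and $u_{s+1}=f_{i_si_{s+1}}(u_s)$. The **closure** consists of the maps $F_{ij}$ for $i\le j$, where $F_{ij}(u)$ is the least element of $C_j$ at which a walk from $u\in C_i$ ends.

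This is the familiar way to store a transitive closure along a chain cover [Jag90]. By monotonicity, each $F_{ij}$ is nondecreasing, $F_{ii}$ is the identity, and

$$F_{ij}(u)=\min_{i\le a<j}f_{aj}(F_{ia}(u))\quad(i<j),\qquad F_{ij}(u)\le F_{aj}(F_{ia}(u))\quad(i\le a\le j).\tag{1}$$

Call a walk **optimal** if $u_s=F_{i_0i_s}(u_0)$ for all $s$. The two parts of (1) give the following.

**Observation 1.** *For all $u\in C_i$ and $j\ge i$, some optimal walk goes from $u$ to $F_{ij}(u)$. Every contiguous part of an optimal walk is optimal.*

Let $X$ be a family of subsets $X_j\subseteq C_j$, each containing the top element of its chain. For $u\in C_j$, let $\lceil u\rceil_X$ be the least element of $X_j$ that is at least $u$. The **restriction** of the system to $X$ has chains $X_j$ and maps $u\mapsto\lceil f_{ij}(u)\rceil_X$. We write $F^X$ for its closure. Rounding only increases elements, so we obtain the following.

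**Observation 2.** *We have $F^X_{ij}(u)\ge F_{ij}(u)$ for all $u\in X_i$. Equality holds if an optimal walk from $u$ to $C_j$ lies in $X$.*

### 2.3 Comparator Networks and Signatures

The material here is Tiskin's algebra of unit-Monge matrices [Tis15], in the comparator language of Krusche and Tiskin [KT09]. We prove what we need.

**Definition 5.** A **network** on wires $1,\dots,N$ is a sequence of comparators. Comparator $p$ puts the larger of the values on wires $p$ and $p+1$ on wire $p$, and the smaller on wire $p+1$. The **signature** $\pi$ of a network is its output on the input $(1,\dots,N)$. For $0\le a,b\le N$, let
$$A_\pi(a,b)=|\{j\le b:\pi(j)>a\}|.$$

The **height** of a 0/1 sequence is the vector $h$ in which $h(b)$ counts the ones among the first $b$ entries. Comparator $p$ changes only $h(p)$, by the rule

$$h(p)\leftarrow\min\{h(p-1)+1,\ h(p+1)\}.\tag{2}$$

**Lemma 2.** *The matrix $A_\pi$ is Monge. Given $\pi$, answering $q$ entry queries to it is a cheap task of size $N+q$. On a 0/1 input of height $h$, a network with signature $\pi$ produces the output of height $h\otimes A_\pi$.*

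*Proof.* The slack in the Monge inequality is the number of $j\in(b,b']$ with $\pi(j)\in(a,a']$, which is nonnegative. To answer queries, sort the values of $\pi$ in every dyadic interval of wires. Each query then reduces to $O(\log N)$ predecessor searches.

Let $\Phi$ be the composition of the updates (2) along the network. It commutes with pointwise minima and with adding constants. Let $h_a(b)=\max\{b-a,0\}$ be the height of $0^a1^{N-a}$. Thresholding commutes with comparators, so $\Phi(h_a)$ is row $a$ of $A_\pi$. Every height has increments in $\{0,1\}$, and therefore $h=\min_a(h(a)+h_a)$. Applying $\Phi$ proves the claim. ∎

## 3 Constant-round Monge Contractions in MPC

In this section we prove Theorems 1 and 2. Each of the four subsections uses the one before it as a subroutine.

### 3.1 Closures of Monotone Systems

Repeated squaring finds the closure of a system with $r$ chains in $O(\log r)$ rounds. We show that a constant number is enough.

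**Lemma 3.** *Computing the closure of a monotone system of size $N$ with $r\le k^7$ chains is a cheap task of size $N$.*

Identify each chain $C_j$ with $\{1,\dots,|C_j|\}$. Algorithm 1 first solves a coarse restriction and uses it to label the elements as big or small. It then handles walks through small elements, and finally walks between big ones.

> **Algorithm 1: Closure**
>
> **Data:** a monotone system $(f_{ij})$ of size $N$ with $r$ chains. **Result:** its closure.
>
> 1. If $N\le k^{180}$, evaluate (1) on one machine and return. Otherwise let $B=\lceil N^{1/3}\rceil$ and $L=rB^2$.
> 2. Let $X_j$ consist of the two ends of $C_j$ and its multiples of $B$. Recursively compute $F^X$. Let $u^-\le u\le u^+$ be the nearest elements of $X$ below and above $u$. Put $G_{ij}(u)=F^X_{ij}(u^+)$.
> 3. Call $u\in C_i$ **big** if $G_{ij}(u^+)-G_{ij}(u^-)>L$ for some $j>i$. Otherwise call it **small**.
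> 4. The **type** of $u\in C_i$ consists of $i$ and the numbers $q_j=\lceil G_{ij}(u)/L\rceil$ for $j\ge i$. For each type that occurs, let $Y_j$ consist of $C_j\cap[(q_j-r-1)L,\ q_jL]$ and the top of $C_j$. For all types in parallel, recursively compute $F^Y$ on the chains $i,\dots,r$. Put $H_{ij}(u)=F^Y_{ij}(u)$, using the type of $u$.
> 5. For $i<j$ and $u\in C_i$, put $K_{ij}(u)=\min_{u'\ge u}\ \min_{i<a\le j}H_{aj}(f_{ia}(u'))$.
> 6. Let $Z_j$ consist of the big elements and the top of $C_j$. Restrict the system $(K_{ij})$ to $Z$, and recursively compute its closure $K^Z$.
> 7. For $i<j$ and $u\in C_i$, return
> $$\min\Big\{K_{ij}(u),\ \min_{i<a\le b<j}K_{bj}\big(K^Z_{ab}(\lceil K_{ia}(u)\rceil_Z)\big)\Big\}.$$

Step 4 is well defined, because $u^+-B\le u\le u^+=G_{ii}(u)$ implies $u\in Y_i$. Step 6 is well defined, because the minimum over $u'$ makes $K_{ij}$ nondecreasing.

The key fact is that the coarse solution predicts a walk for as long as the walk avoids big elements.

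**Lemma 4.** *Let $u_0\in C_i,\dots,u_m\in C_j$ be an optimal walk in which $u_0,\dots,u_{m-1}$ are small. Then $G_{ij}(u_0)-rL\le u_m\le G_{ij}(u_0)$.*

*Proof.* The upper bound follows from Observation 2 and monotonicity. For the lower bound, let $u_s\in C_{i_s}$ with $s<m$. In the restriction to $X$, the image of $u_s^-$ in chain $i_{s+1}$ is at most $u_{s+1}^+$. Hence $G_{i_sj}(u_s^-)\le G_{i_{s+1}j}(u_{s+1})$. Since $u_s$ is small,
$$G_{i_sj}(u_s)=G_{i_sj}(u_s^+)\le G_{i_{s+1}j}(u_{s+1})+L.$$
Sum these $m\le r-1$ inequalities, and use $G_{jj}(u_m)=u_m^+\le u_m+L$. ∎

*Proof of Lemma 3.* We first prove correctness. Observation 2 gives $H\ge F$. By (1) and monotonicity, it follows that $K\ge F$, that $K^Z\ge F$, and that every term in step 7 is at least $F_{ij}(u)$.

Consider an optimal walk from $u\in C_i$ to $C_j$ whose elements are small, except possibly the last. Lemma 4, applied to each prefix, shows that the walk lies in the sets $Y$ of the type of $u$. Thus $H_{ij}(u)=F_{ij}(u)$.

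Next consider an optimal walk with at least one step whose *internal* elements are small. Applying the previous paragraph from its second element onward gives $K_{ij}(u)=F_{ij}(u)$.

Finally, cut an arbitrary optimal walk at its big internal elements. By Observation 1, each piece is optimal and has small internal elements, so $K$ maps its first element to its last. If there is no cut, the first term of step 7 equals $F_{ij}(u)$. Otherwise the cut points form a walk in the restriction of $K$ to $Z$. The term in which $a$ and $b$ are the chains of the first and last cut points then equals $F_{ij}(u)$.

We now bound the sizes of the three kinds of recursive calls.

- In step 2, the size is at most $N/B+2$.
- In step 4, each size is at most $(r+1)L+2\le16r^2N^{2/3}\le k^{15}N^{2/3}$. For fixed $i$, each $q_j$ is nondecreasing in $u$ and takes at most $\lceil N/L\rceil$ values. So at most $r^2\lceil N/L\rceil$ types occur in total.
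- For step 6, fix $i$ and $j$. The increments of $G_{ij}$ between consecutive elements of $X_i$ sum to at most $N$, so at most $N/L$ of them exceed $L$. A chain therefore has at most $rB\cdot N/L=N/B$ big elements.

Since $N>k^{180}$, every call has size at most $N^{3/4}$. The original size is $k^{O(\ell)}$, so the recursion has depth $O(\log\ell)$. Each call runs three recursive stages in sequence. Its other operations are lookups, sorts and suffix minima on $Nr^{O(1)}$ words. This gives $3^{O(\log\ell)}=\ell^{O(1)}$ steps.

The sum of the sizes grows by a factor of $O(r^3)$ per level. The total memory and work are therefore $Nk^{O(\log\ell)}$. ∎

### 3.2 Contractions on Catch Digraphs

Our next object is a layered version of the interval catch digraphs of Maehara [Mae84].

**Definition 6.** A **catch digraph with $r$ rows** has vertices $1,\dots,N$, and each vertex $v$ has a row $\rho(v)\in\{1,\dots,r\}$. For each row $i<\rho(v)$ we are given an interval $J_i(v)$ of vertices that *contains $v$*. The arcs from $v$ go to the row-$i$ vertices of $J_i(v)$, for all $i<\rho(v)$.

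**Lemma 5.** *Given a catch digraph with $r\le k^5$ rows and a set of target vertices, finding all vertices that reach a target is a cheap task of size $N$.*

*Proof.* Put $J_i(v)=\emptyset$ for $i\ge\rho(v)$. Put $J_0(v)=\{v\}$ if $v$ is a target, and $J_0(v)=\emptyset$ otherwise.

We maintain a partition of the vertices into intervals, called blocks. For a block $I$, a vertex $v\in I$ and $0\le i\le r$, we store $\mathrm{hull}_I(v,i)$. This is the smallest interval that contains $J_i(u)$ for every $u$ reachable from $v$ inside $I$, including $v$ itself.

Initially the blocks are singletons. Each phase merges groups of up to $k$ consecutive blocks, so one block remains after $O(\ell)$ phases. At that point, $v$ reaches a target exactly when its hull for $i=0$ is nonempty.

Every nonempty $J_i(u)$ with $u\in I$ contains a point of $I$. Hence, outside $I$, the hull coincides with the union of these intervals. This gives the following property.

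> $(*)$ A row-$i$ vertex $w\notin I$ lies in $\mathrm{hull}_I(v,i)$ if and only if some path from $v$ to $w$ stays in $I$ until its last arc.

Consider a group of blocks with union $I^*$. For each block and each row, create two chains. One consists of the prefixes of that row within the block, and the other of its suffixes. Order each chain by *reverse* inclusion, so that the empty set is the top and a minimum is a union. Number these chains, of which there are at most $2kr\le k^7$, in order of decreasing row.

Let $v$ be in block $I$, and let $c$ be a chain of row $i$ in block $I'$. We define an element $g_c(v)$ of $c$. It is the set of row-$i$ vertices of $I'$ in $\mathrm{hull}_I(v,i)$ in the following two cases:

- $I'$ is to the right of $I$, and $c$ is a chain of prefixes;
- $I'$ is to the left of $I$, and $c$ is a chain of suffixes.

In all other cases $g_c(v)=\emptyset$. The set $g_c(v)$ does belong to $c$, because the hull is either empty or meets $I$. It is empty unless $i<\rho(v)$.

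For $c'<c$, define $f_{c'c}(P)=\bigcup_{v\in P}g_c(v)$. These maps are monotone, and we compute their closure $F$ by Lemma 3. Put
$$R_c(v)=\bigcup_{c'\le c}F_{c'c}(g_{c'}(v)).$$

We claim that $\bigcup_cR_c(v)$ is the set of vertices reached from $v$ by a path in $I^*$ whose last arc changes blocks. Cut such a path after each arc that changes blocks. By $(*)$, the successive cut points belong to the successive sets of a walk that starts at some $g_{c'}(v)$. Conversely, $(*)$ and induction show that every member of a set on such a walk is reached by such a path.

Every path from $v$ in $I^*$ either stays in the block of $v$, or enters its final block for the last time at a vertex of some $R_c(v)$. Therefore $\mathrm{hull}_{I^*}(v,i)$ is the smallest interval containing the old $i$-th hulls of $v$ and of all vertices in the sets $R_c(v)$.

We represent each prefix or suffix by its length. The maps $f_{c'c}$ and the combined hulls of all prefixes and suffixes are then prefix computations, and the remaining operations are lookups. The sizes of the systems in a phase sum to $O(N)$, so each phase is cheap. ∎

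### 3.3 Preorder Scaling for Monge Products

We can now prove our first theorem, in the following form.

**Theorem 1 (restated).** *Given $d_0$ and $N\times N$ Monge matrices $A_1,\dots,A_k$, all with integer entries of magnitude $n^{O(1)}$, computing $d_1,\dots,d_k$ is a cheap task of size $N$.*

Let $V_0,\dots,V_k$ be disjoint copies of $\{1,\dots,N\}$, called layers. The matrix $A_i$ has rows $V_{i-1}$ and columns $V_i$. As in scaling algorithms for shortest paths [Gab85], we maintain estimates $\varphi_i$ with $\varphi_0=d_0$ and $|\varphi_i-d_i|\le E$ in every coordinate. Algorithm 2 reduces $E$ by a factor of $k$.

> **Algorithm 2: Refine**
>
> **Data:** estimates $\varphi_i$ with error at most $E$. **Result:** estimates with error at most $E/k$.
>
> 1. For all $i\ge1$ and $b\in V_i$, compute $\beta(b)=\min_a(\varphi_{i-1}(a)+A_i(a,b))$. Let $\mathrm{par}(b)$ be the first minimizer.
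> 2. For all $i\ge1$ and $a\in V_{i-1}$, compute $\alpha(a)=\min_b(A_i(a,b)-\beta(b))$. Define, without storing it, $M(a,b)=A_i(a,b)-\alpha(a)-\beta(b)$.
> 3. Let $g=E/k^3$. Put $x(a)=\lceil(\varphi_{i-1}(a)+\alpha(a))/g\rceil$ and $y(b)=\lceil(\beta(b)-\varphi_i(b))/g\rceil$.
> 4. Using Lemma 8, compute the integer vectors given by $e_0=0$ and
> $$e_i(b)=\min_{a:\,M(a,b)\le2E}\big(e_{i-1}(a)+x(a)+\lceil M(a,b)/g\rceil+y(b)\big).\tag{3}$$
> 5. Return the vectors $\varphi_i+g\,e_i$.

Steps 1 and 2 treat all layers in parallel and are cheap by Lemma 1. The map $\mathrm{par}$ is nondecreasing on each layer. We begin with the shape of $M$.

**Lemma 6.** *For all $a\in V_{i-1}$ and $b\in V_i$,*
$$0\le M(a,b)\le\varphi_{i-1}(a)+A_i(a,b)-\beta(b).\tag{4}$$
*Column $b$ of $M$ is nonincreasing up to $\mathrm{par}(b)$, is zero there, and is nondecreasing afterwards.*

*Proof.* By the definition of $\alpha$, the Monge matrix $M$ is nonnegative and has a zero in every row. By the definition of $\beta$, we have $\alpha(a)\ge-\varphi_{i-1}(a)$. This gives (4), and hence $M(\mathrm{par}(b),b)=0$.

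Let $a<a'\le\mathrm{par}(b)$, and choose $b'$ with $M(a',b')=0$. If $b'\le b$, then
$$M(a,b')+M(a',b)\le M(a,b)+M(a',b')=M(a,b).$$
If $b'>b$, then
$$M(a',b)+M(\mathrm{par}(b),b')\le M(a',b')+M(\mathrm{par}(b),b)=0.$$
In both cases $M(a',b)\le M(a,b)$. Reversing the orders of both layers proves the claim on the other side of $\mathrm{par}(b)$. ∎

**Lemma 7.** *The estimates returned by Algorithm 2 have error at most $E/k$. Moreover, $|e_i(b)|\le2k^3$ and $|y(b)|\le2k^3$.*

*Proof.* Since $|\varphi_{i-1}-d_{i-1}|\le E$, we have $|\beta(b)-d_i(b)|\le E$. Thus $|\beta(b)-\varphi_i(b)|\le 2E$, which bounds $y$.

Let $\Delta_i=d_i-\varphi_i$. The recurrence for $d_i$ can be written as
$$\Delta_i(b)=\min_a\Big(\Delta_{i-1}(a)+[\varphi_{i-1}(a)+\alpha(a)]+M(a,b)+[\beta(b)-\varphi_i(b)]\Big).$$
If $a$ attains this minimum, then (4) gives $M(a,b)\le d_i(b)+E-\beta(b)\le2E$. So the restriction on $a$ in (3) keeps every true minimizer.

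Apart from that restriction, (3) only rounds three terms up to multiples of $g$. By induction on $i$,
$$\Delta_i\le g\,e_i\le\Delta_i+3ig.$$
The new error is at most $3kg\le E/k$, and $|e_i(b)|\le k^3+3k\le2k^3$. ∎

It remains to evaluate (3) without visiting the layers one by one. This is where we use the preorder.

**Lemma 8.** *Step 4 of Algorithm 2 is a cheap task of size $N$.*

*Proof.* The map $\mathrm{par}$ defines a forest whose roots are $V_0$. We first find all ancestors of every vertex. Apply Lemma 3 to the chains $V_k,\dots,V_0$, each extended by a top element $\infty$. Between consecutive chains use $\mathrm{par}$, with $\infty\mapsto\infty$, and let all other maps be constantly $\infty$.

Now sort the vertices lexicographically by their paths from the root. This is the preorder of the forest. Because $\mathrm{par}$ is monotone, it agrees with the given order within each layer. Also, $b\in V_i$ comes after $\mathrm{par}(b)$ and before the next vertex of $V_{i-1}$. This gives the following property.

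> $(**)$ Let $W$ be an interval of $V_{i-1}$ that contains $\mathrm{par}(b)$. The smallest preorder interval containing $W\cup\{b\}$ meets $V_{i-1}$ exactly in $W$.

Next we build a digraph. For every forest vertex $b$ and every integer $t$ with $|t|\le6k^3$, create a vertex $\langle b,t\rangle$. If $b\notin V_k$, also create $\langle b,t\rangle'$. For $a\in V_{i-1}$ and $b\in V_i$, the arcs are
$$\langle b,t\rangle\to\langle a,s\rangle'\quad\text{if } M(a,b)\le\min\{2E,\ g\,(t-s-y(b))\},$$
$$\langle a,s\rangle'\to\langle a,t\rangle\quad\text{if } t+x(a)\le s.$$
The targets are the vertices $\langle a,t\rangle$ with $a\in V_0$ and $t\ge0$.

We claim that for $b\in V_i$, the vertex $\langle b,t\rangle$ reaches a target if and only if $e_i(b)\le t$. This holds for $i=0$, and we proceed by induction. If $\langle b,t\rangle$ reaches a target, then the conditions on the first two arcs of the path, together with (3), give $e_i(b)\le t$.

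Conversely, suppose that $e_i(b)\le t$. Let $a$ attain (3), and put
$$s=e_{i-1}(a)+x(a)=e_i(b)-\lceil M(a,b)/g\rceil-y(b).$$
By Lemma 7, $|s|\le6k^3$. Hence the path $\langle b,t\rangle\to\langle a,s\rangle'\to\langle a,e_{i-1}(a)\rangle$ exists, and it extends to a target.

Finally, we check that this is a catch digraph. A row is specified by a layer, by whether its vertices are primed, and by the integer $t$. There are $(2k+1)(12k^3+1)\le k^5$ rows. Number them by layer, with the unprimed rows of a layer before its primed rows. Then every arc goes to a lower row. Lay out the vertices in preorder, keeping the copies of each forest vertex consecutive.

For a vertex $v$ and a lower row, take the smallest interval that contains $v$ and its out-neighbors in that row. We must show that it contains no other vertex of that row.

- If there are no such out-neighbors, the interval is $\{v\}$.
- If $v=\langle a,s\rangle'$, the interval contains only copies of $a$.
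- If $v=\langle b,t\rangle$, its out-neighbors are the copies of a set $W=\{a:M(a,b)\le\tau\}$ with $\tau\ge0$. By Lemma 6, $W$ is an interval containing $\mathrm{par}(b)$, so $(**)$ applies.

By Lemma 6, the ends of each $W$ can be found by $k$-ary search on the two sides of $\mathrm{par}(b)$. The digraph has at most $k^5N$ vertices, so Lemma 5 decides all the inequalities $e_i(b)\le t$. Since $|e_i(b)|\le 2k^3$, these determine $e_i(b)$. ∎

*Proof of Theorem 1.* Start with $\varphi_0=d_0$ and $\varphi_i=0$ for $i\ge1$. Let $E=k^{O(\ell)}$ be a power of $k$ that bounds every $|d_i(b)|$. Run Algorithm 2 for $O(\ell)$ phases, until the error is at most $1/k$, and round to the nearest integers. All numbers that occur are multiples of $k^{-3}$ of magnitude $n^{O(1)}$, so each fits in $O(1)$ words. Every phase is correct by Lemma 7 and cheap by Lemmas 1 and 8. ∎

### 3.4 Contracting Signatures

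Theorem 1 lets us run 0/1 inputs through $k$ networks. To run a whole permutation, we first track its values coarsely. We then recurse within each class of values.

**Theorem 2 (restated).** *Given the signatures $\pi_1,\dots,\pi_k$ of networks on $N$ wires, computing the signature $\pi$ of their concatenation is a cheap task of size $N$.*

*Proof.* By Lemma 2, $A_\pi=A_{\pi_1}\otimes\dots\otimes A_{\pi_k}$. If $N\le k$, we compute this product on one machine and read off $\pi$.

Otherwise, split the values $1,\dots,N$ into at most $k$ intervals of length at most $\lceil N/k\rceil$, called *colors*. For each boundary $a$ between colors, run the input $0^a1^{N-a}$ through the networks, using Theorem 1 and Lemma 2. Thresholding commutes with comparators. So these runs tell us, for the input $(1,\dots,N)$, the color on every wire before and after each network.

Fix a color $c$, and consider the subsequence of values of that color. A comparator whose two inputs both have color $c$ acts as a comparator on two consecutive members of this subsequence. Any other comparator leaves the subsequence unchanged. Moreover, the colors after a comparator depend only on the colors before it.

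Thus the $i$-th network acts on the subsequence as a smaller network. This smaller network is the same for all inputs with the given colors. Let $\sigma_{i,c}$ be its signature. The final order within color $c$ is the signature of the concatenation of the smaller networks for $i=1,\dots,k$. We find it recursively, for all colors in parallel. Together with the final colors, these orders determine $\pi$.

It remains to compute $\sigma=\sigma_{i,c}$. Before the $i$-th network, let $h^>$ be the height of the indicator of "color greater than $c$", and let $h^\ge$ be that of "color at least $c$". Let $a_t$ be the $t$-th wire of color $c$ before this network, with $a_0=0$. Let $b_q$ be the $q$-th wire of color $c$ after it.

Take an input with these colors in which the values of color $c$ increase from left to right. Threshold it so that the lower colors and the first $t$ values of color $c$ become $0$, and all other values become $1$. The output on wire $b_q$ is then $1$ exactly when $\sigma(q)>t$.

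This 0/1 input has height $h^>(a)$ for $a\le a_t$, and $h^\ge(a)-t$ for $a\ge a_t$. By Lemma 2, the output height at $b$ is
$$\min\Big\{\min_{a\le a_t}\big(h^>(a)+A_{\pi_i}(a,b)\big),\ \ \min_{a\ge a_t}\big(h^\ge(a)+A_{\pi_i}(a,b)\big)-t\Big\}.$$
These are range minima in two Monge matrices that do not depend on $t$, so Lemma 1(b) evaluates them in batches. The heights at $b_q$ and $b_q-1$ decide whether $\sigma(q)>t$. A $k$-ary search over $t$, run for all $q$ at once, finds $\sigma$.

There are at most $k^2$ pairs $(i,c)$, so one level of the recursion is cheap. The recursive instances have exactly $N$ wires in total, so the memory overhead does not compound. There are $O(\ell)$ levels. ∎

## 4 Applications

We now prove Theorem 3, with one lemma for each of its parts. Sections 4.1 and 4.2 use Theorem 2, and Section 4.3 uses Theorem 1.

All three share the following view of a dynamic programming table. The table has points $(i,j)$ with $0\le i\le m$ and $0\le j\le m'$, where $i$ grows downward. The *position* of $(i,j)$ is $m+j-i$. A *staircase* goes from $(m,0)$ to $(0,m')$ by unit steps up or right, and has one point at each position.

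We sweep a staircase from the left and top sides of the table to the bottom and right sides. Processing cell $(i,j)$ replaces the point $(i-1,j-1)$ by $(i,j)$, which has the same position $p$. At that moment, the points at positions $p-1$ and $p+1$ are $(i,j-1)$ and $(i-1,j)$.

Two cells that are incomparable in the coordinatewise order have positions at least two apart, so their updates commute. If a rectangle of cells is cut into a grid of smaller rectangles, we may therefore process these one after another in row-major order. Each acts on an interval of positions.

### 4.1 Edit Distance and Longest Common Subsequence

**Lemma 9.** *Edit distance and the length of an LCS can be computed in $(1/\gamma)^{O(1)}$ MPC rounds with $O(n^{2-\epsilon+\gamma})$ total memory and $O(n^2)$ work.*

*Proof.* Let $x$ and $y$ have lengths $m$ and $m'$. Let $\Lambda(i,j)$ be the LCS length of their prefixes of lengths $i$ and $j$. Label the point $(i,j)$ with $j-\Lambda(i,j)$. On the initial staircase, the labels form the height of $0^m1^{m'}$.

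If $x_i=y_j$, then $\Lambda(i,j)=\Lambda(i-1,j-1)+1$, so the cell leaves the labels unchanged. Otherwise $\Lambda(i,j)=\max\{\Lambda(i,j-1),\Lambda(i-1,j)\}$, so the cell performs the update (2).

As in [KT09], let $\mathcal N(x,y)$ be the network with one comparator for each mismatching cell, at the position of that cell. If $\pi$ is its signature, then the final label at position $m'$ gives
$$\Lambda(m,m')=m'-A_\pi(m,m').\tag{5}$$

Cut the table into rectangles of side at most $s=\lceil n^\epsilon\rceil$. One machine computes the signature of each rectangle from its two substrings, by simulating the comparators in $O(s)$ memory and $O(s^2)$ time. In total, this takes $O(n^{2-\epsilon})$ memory and $O(n^2)$ work.

In each later phase, merge groups of up to $\sqrt k\times\sqrt k$ rectangles. Extend their signatures by the identity to all wires of the merged rectangle, and apply Theorem 2. The instances in a phase have $O(n^{2-\epsilon})$ wires in total. After $O(\ell)$ phases we have $\pi$, and (5) gives the LCS length. These phases use $O(n^{2-\epsilon+\gamma})$ memory and work.

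For edit distance we use a standard reduction [Tis08]. Insert a new symbol $\#$ before every character of both strings, and let $\Lambda$ refer to the new strings. Put $D(i,j)=i+j-\Lambda(2i,2j)$. If $x_i=y_j$, then $\Lambda(2i,2j)=\Lambda(2i-2,2j-2)+2$. Otherwise, expanding the LCS recurrence gives
$$\Lambda(2i,2j)=\max\{\Lambda(2i-2,2j),\ \Lambda(2i,2j-2),\ \Lambda(2i-2,2j-2)+1\}.$$
Thus $D$ satisfies the recurrence and the boundary conditions of edit distance. ∎

### 4.2 Longest Increasing Subsequence

**Lemma 10.** *The length of an LIS can be computed in $(1/\gamma)^{O(1)}$ MPC rounds with $O(n^{1+\gamma})$ total memory.*

*Proof.* Replace the values by their ranks, giving the earlier of two equal values the larger rank. Call the resulting sequence $x$. Its LIS length is the LCS length of $x$ and its sorted copy $\mathrm{sort}(x)$.

Following [Tis15], we maintain a partition of $x$ into segments. For each segment $z$ we store the signature of $\mathcal N(z,\mathrm{sort}(z))$, which has $2|z|$ wires. For a single element this signature is the identity.

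Each phase merges up to $k$ consecutive segments $z_1,\dots,z_k$ into one segment $z$. Let $y=\mathrm{sort}(z)$. The network $\mathcal N(z,y)$ is the concatenation of the strips $\mathcal N(z_t,y)$, each placed on an interval of wires. By Theorem 2, it suffices to find the signatures of these strips.

View the wires as the edges of the staircase. A mismatching cell sends the larger of its left and top inputs down, and the smaller to the right. In $\mathcal N(z_t,y)$ on the sorted input, the value $|z_t|+j$ enters column $j$ from the top, and all values that enter this column from the left are smaller.

Suppose that $y_j$ does not occur in $z_t$. Then the top value goes straight down to output wire $j$, and the other values cross the column unchanged. Deleting all such columns leaves $\mathcal N(z_t,\mathrm{sort}(z_t))$. So the remaining values appear on the remaining output wires in the relative order given by the stored signature of $z_t$. Sorting and lookups therefore produce the signature of the strip.

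There are $O(\ell)$ phases, and each is a cheap task of size $O(n)$. Equation (5) gives the answer. ∎

### 4.3 Weighted Edit Distance and Dynamic Time Warping

Both problems are instances of the recurrence
$$D(i,j)=\min\{D(i,j-1)+w_0(i,j),\ D(i-1,j-1)+w_1(i,j),\ D(i-1,j)+w_2(i,j)\}\tag{6}$$
with given values for $i=0$ and for $j=0$. For weighted edit distance, these boundary values are prefix sums of costs. For dynamic time warping, the three weights of a cell are equal, and a sufficiently large integer replaces the infinite boundary values.

**Lemma 11.** *Suppose that $m,m'\le n$ and that all weights and boundary values in (6) are integers in $[0,W]$, where $W=n^{O(1)}$. Then $D(m,m')$ can be computed in $(1/\gamma)^{O(1)}$ MPC rounds with $O(n^{2+\gamma})$ total memory.*

*Proof.* Let $\omega=2nW+1$. A rectangle with positions $[p_0,p_1]$ maps the values on its left and top sides to the values on its bottom and right sides. This map is given by a min-plus matrix $U$. Every entry of $U$ is either $\infty$ or lies in $[0,\omega)$. The diagonal entries are finite, and $U(p_0,p_0)=U(p_1,p_1)=0$.

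Say that an integer Monge matrix $T$ *represents* $U$ if $\min\{T,\omega\}=\min\{U,\omega\}$ in every entry. A single cell is represented by
$$\begin{pmatrix}0&w_0&2\omega\\ \omega&w_1&\omega\\ 2\omega&w_2&0\end{pmatrix}.$$
Since all entries are nonnegative, a product of representing matrices represents the product.

We also need to extend $T$ to a larger interval of positions, on which the rectangle acts as the identity. Let $\bar a$ be the point of $[p_0,p_1]$ nearest to $a$, and put
$$T'(a,b)=T(\bar a,\bar b)+\omega\,\big|(a-\bar a)-(b-\bar b)\big|.$$
Both $\bar a$ and $a-\bar a$ are nondecreasing in $a$, and the matrix $|a-b|$ is Monge. Hence $T'$ is Monge. It equals $T$ on $[p_0,p_1]^2$, is zero on the rest of the diagonal, and is at least $\omega$ everywhere else. So it represents the extended map.

Start from single cells, and in each phase merge groups of up to $\sqrt k\times\sqrt k$ rectangles. We store one representing matrix explicitly for each rectangle. Each row of a merged matrix is one instance of Theorem 1, with $d_0$ the corresponding row of the first extended factor.

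In a phase, the sizes of these instances sum to $O(n^2)$. All their entry queries are answered together by lookups in the $O(n^2)$ stored entries.

Entry $(a,b)$ of a product is at most entry $(a,b)$ of the first factor plus the entries $(b,b)$ of the other factors. The largest entry therefore grows by at most $(2n+k)\omega$ per phase, and it remains $n^{O(1)}$.

After $O(\ell)$ phases we have a matrix that represents the whole table. Replace its entries that are at least $\omega$ by $\infty$, and apply it to the boundary values. ∎

Lemmas 9, 10 and 11 together prove Theorem 3.
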